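\documentclass[12pt,reqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=25mm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{definition}[thm]{Definition}
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\Db}{\mathbf{D}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\ff}{\varphi}
\newcommand{\p}{\partial}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\ord}{\operatorname{ord}}
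\newcommand{\Pic}{\operatorname{Pic}}

\begin{document}

\title{Polarizations and isomorphisms\\ of rings of differential operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a smooth complex affine variety, $D(X)$ its ring of differential
operators. We prove that $D(X)$ does not determine $X$, in any dimension greater
than one. There are infinitely many pairwise non-homeomorphic surfaces with the
same ring, and there are contractible threefolds, depending on any given number of
moduli, with the same ring.

Let $X$ be a surface fibred in affine lines over an affine curve. Then $D(X)$ has
many polarizations, and their classes differ by half the difference of the
canonical classes. From this formula we derive the classification of the rings
$D(X)$ for all smooth affine surfaces, except those fibred in lines over $\A^1$
or $\PP^1$.
\end{abstract}

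\section{Introduction}

Let $X$ be an irreducible affine variety over $\C$, $\OO(X)$ its algebra of
functions, $D(X)$ the $\C$-algebra of differential operators on $\OO(X)$. The
{\em isomorphism problem} asks whether two smooth affine varieties with
$D(X)\cong D(Y)$ have to be isomorphic, see \cite{BW}, \cite{Ti}.

It is known that the answer is positive for curves. If singularities are allowed,
there are counterexamples, found by T.~Levasseur, S.~P.~Smith and J.~T.~Stafford,
\cite{LSS}, and for curves by G.~Letzter, \cite{Le}. The classification of the
rings $D(X)$ for curves is described in \cite{BW}. For smooth varieties of any
dimension A.~Tikaradze, \cite{Ti}, proved that $D(X)$ determines the symplectic
variety $T^*X$. We know of no earlier counterexample which is both smooth and affine.

Our first result answers the question.

\begin{thm}\label{th1}
Let $n\ge1$ and let $g$ be a polynomial of degree $r\ge2$ with simple roots. Let
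$X_{n,g}$ be the smooth surface $x^ny=g(z)$ in $\A^3$. Then, up to isomorphism,
$D(X_{n,g})$ depends only on $r$.
\end{thm}

For $g=z^2-1$ these are the Danielewski surfaces. They are pairwise
non-homeomorphic, their first homology at infinity being $\Z/2n$, \cite{Fi}. For
fixed $n\ge2$ the surface determines the set of roots of $g$ up to an affine
transformation, \cite{ML2}, so one algebra serves a family with $r-2$ moduli.
Multiplying by a torus gives counterexamples in all higher dimensions, since an
isomorphism of the products preserves units and hence the fibres over the torus.

Theorem \ref{th1} is a case of a classification. An {\em $\A^1$-fibration} of a
smooth affine surface $X$ is a surjective morphism $\pi:X\to C$ to a smooth curve
whose generic fibre is the affine line over $\C(C)$. Choose a rational $2$-form on
$X$ without zeros or poles on the generic fibre. For an irreducible component $L$ of
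a closed fibre, denote by $m_L$ its multiplicity and by $\ell_L$ the order of the
form along $L$.

\begin{definition}\label{defsim}
Two $\A^1$-fibrations $X\to C$, $Y\to C$ are {\em similar} if for every $c\in C$
there is a bijection $L\mapsto L'$ between the components of their fibres over $c$
such that

1) $m_{L'}=m_L$,

2) the number $(\ell_{L'}-\ell_L)/m_L$ depends only on $c$.
\end{definition}

The forms are unique up to factors from $\C(C)$, so their choice is irrelevant.

\begin{thm}\label{th2}
Let $X$ and $Y$ be smooth affine surfaces.

a) If $X$ and $Y$ have similar $\A^1$-fibrations over an affine curve, then
$D(X)\cong D(Y)$.

b) Suppose $X$ has no $\A^1$-fibration over $\A^1$ or $\PP^1$. If $D(X)\cong D(Y)$,
then either $X\cong Y$, or $X$ and $Y$ are as in a).
\end{thm}

For example, b) applies to every irrational surface and to every surface with a
nonconstant unit. We say that $X$ is {\em determined} by $D(X)$ if any smooth affine
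$Y$ with $D(Y)\cong D(X)$ is isomorphic to $X$.

\begin{thm}\label{th3}
Let $X$ be a smooth affine surface.

a) If $X$ has no $\A^1$-fibration over an affine curve or over $\PP^1$, then it is
determined by $D(X)$.

b) If $X$ has an $\A^1$-fibration over an affine curve $C$, then it is determined by
$D(X)$ if and only if $C$ is rational and $X\cong C\times\A^1$.
\end{thm}

Counterexamples exist even among contractible varieties.

\begin{thm}\label{th4}
Fix $d\ge2$. For a polynomial $q$ with $q(0)=1$ let $V_q\subset\A^4$ be the
threefold $t^dy=z^2+u^3+tq(t)$. Then all the algebras $D(V_q)$ are isomorphic.
\end{thm}

By \cite{DMP}, the $V_q$ are smooth and contractible, and $V_q$ determines $q$ modulo
$t^{d-1}$ up to a rescaling of $t$.

Three questions are not decided here: the full classification for surfaces fibred
over $\A^1$, the case of surfaces fibred only over $\PP^1$, and whether $\A^n$ is
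determined by the Weyl algebra for $n\ge3$.

Our approach comes from the paper of P.~Bressler and J.~Donin, \cite{BD}. They study a
quantized algebra $\cA$ through a commutative subalgebra $\OO$, a {\em polarization},
and the extension
$$0\longrightarrow\OO\longrightarrow F(\cA)\longrightarrow T_\OO\longrightarrow0,
\qquad F(\cA)=\{a\in\cA;\ [a,\OO]\subset\OO\}.$$
For star-products they prove that the class $\cl(\cA,\OO)$ of this extension,
normalized and corrected by half the Chern class of the polarization, is the Fedosov
class. In particular, the corrected class does not depend on $\OO$. In the algebraic
setting a polarization with base $Y$ is a presentation of $\cA$ as an algebra of
twisted differential operators on $Y$, \cite{BB}, and $\cA\cong D(Y)$ if its class
vanishes. So we look for a second polarization of $\cA=D(X)$, and expect its class to be
\begin{equation}\label{mF}
\cl\big(D(X),\OO(Y)\big)=\tfrac12(K_Y-K_X).
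\end{equation}
Condition 2) of Definition \ref{defsim} is the vanishing of the right hand side.

The results of \cite{BD} concern formal series in the deformation parameter and
cannot be applied to $D(X)$ directly. We prove (\ref{mF}) by following their plan:
we show that the possible error does not depend on the parameter, and then find it by
comparing a change of sign of the parameter with the passage to the opposite algebra.
For the first step we use the centre in characteristic $p$, as in \cite{Ts},
\cite{BK}, \cite{Ti}. The second polarization is obtained from a fibrewise Fourier
transform, which for vector bundles is classical, \cite{Br}. Its poles are removed by
using the affineness of both $X$ and $Y$. This is modelled on W.~Danielewski's
argument in the cancellation problem, \cite{Da}, \cite{Fi}. The use of ad-nilpotent
elements to recover a variety goes back to L.~Makar-Limanov, \cite{ML1}.

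Section 2 is local: we attach a residue to an automorphism of operators near a
fibre. In Section 3 we construct the polarizations, prove (\ref{mF}), and deduce
Theorems \ref{th1}, \ref{th2} a) and \ref{th4}. In Section 4 we prove Theorems
\ref{th2} b) and \ref{th3}.

\section{The residue of an automorphism}

\subsection{Notation}
Put $R=\C[[t]]$, $\KK=\C((t))$. Let $\WW$ be the algebra of operators on $\KK[w]$
generated by $\KK[w]$, $\p_t$, $\p_w$, and $\WW_+$ the subalgebra generated by $R[w]$,
$\p_t$, $\p_w$. The centralizer of $t$ in $\WW$ is the Weyl algebra
$A=\KK\langle w,\p_w\rangle$. Put $A_+=A\cap\WW_+$.

Let $\GG$ be the group of automorphisms of $\WW$ identical on $\KK$, and $\GG_+$ the
stabilizer of $\WW_+$ in $\GG$. Any $\ff\in\GG$ preserves $A$ and the coset $\p_t+A$.
Hence the automorphisms
$$\tau_\mu|_A=\mathrm{id},\qquad \tau_\mu(\p_t)=\p_t+\mu/t,\qquad\mu\in\C,$$
are central in $\GG$.

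An element $f$ of an algebra is {\em ad-nilpotent} if $\ad f$ is locally nilpotent.
We then write $\e(f)=\exp(\ad f)$. This automorphism preserves every subalgebra
containing $f$. For $f\in\KK[z]$, with partial derivatives $f_t$, $f_z$, we have the
{\em elementary} automorphisms
\begin{equation}\label{elem}
\begin{array}{llll}
\e(f(w)):& w\mapsto w,&\p_w\mapsto\p_w-f_z(w),&\p_t\mapsto\p_t-f_t(w),\\[2pt]
\e(f(\p_w)):& w\mapsto w+f_z(\p_w),&\p_w\mapsto\p_w,&\p_t\mapsto\p_t-f_t(\p_w).
\end{array}
\end{equation}
Let $\EE\subset\GG$ be the group they generate, and $\EE_0$ the subgroup generated by
those with $f\in\C[t^{\pm1},z]$.

\begin{lemma}\label{lem21}
a) Every element of $\GG$ has the form $\tau_\mu\gamma$ with $\gamma\in\EE$.

b) Let $\BB\supset R$ be a subalgebra of $\WW$ such that $\WW=\bigcup_Nt^{-N}\BB$.
Then for every $\gamma\in\EE$ there is $\delta\in\EE$ with $\delta(\BB)=\BB$ and
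$\delta\gamma\in\EE_0$.
\end{lemma}

\begin{proof}
a) By Dixmier's theorem (\cite{Di}, Th\'eor\`eme 8.10), the automorphism group of the
first Weyl algebra over a field of characteristic zero is generated by the
$\e(f(w))$ and $\e(f(\p_w))$. So we may assume that $\ff\in\GG$ is identical on $A$.
Then $\ff(\p_t)-\p_t$ commutes with $A$ and lies in $\KK$. Writing it as $\mu/t-f_t$,
$f\in\KK$, we get $\ff=\tau_\mu\e(f)$.

b) Let $\gamma=\e(f_1)\cdots\e(f_n)$ with elementary factors. Add to $f_j$ a polynomial
$\epsilon$ in the same variable, of degree at most $\deg f_j$, with coefficients in
$t^NR$. This multiplies $\gamma$ on the left by $\e(\gamma_j(\epsilon))$, where
$\gamma_j=\e(f_1)\cdots\e(f_{j-1})$. Since $\gamma_j$ is $\KK$-linear,
$\gamma_j(\epsilon)\in\BB$ for large $N$. In this way we truncate the coefficients of
$f_1,\dots,f_n$, one polynomial at a time.
\end{proof}

\subsection{Independence of the parameter and the opposite algebra}
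We will use Jacobson's formula in characteristic $p$: if $h$ lies in a commutative
subalgebra stable under $\ad v$, then
\begin{equation}\label{jac}
(v+h)^p=v^p+(\ad v)^{p-1}(h)+h^p.
\end{equation}

\begin{propn}\label{prop22}
If $\gamma\in\EE$ and $\tau_\mu\gamma\in\GG_+$, then $\mu=0$.
\end{propn}

\begin{proof}
By Lemma \ref{lem21} b) we may assume that $\gamma=\e(f_1)\cdots\e(f_n)$, where the
$f_j$ have coefficients in $B[t^{\pm1}]$ for a finitely generated ring $B\subset\C$.
Let $\lambda$ be a variable. Put
$$f^\lambda(t,z)=\lambda^{-2}f(t,\lambda z),\qquad
\gamma_\lambda=\e(f_1^\lambda)\cdots\e(f_n^\lambda).$$
Here $\lambda^2$ plays the role of the deformation parameter. Formulas (\ref{elem})
have no denominators. So $\gamma_\lambda$ is an automorphism of the Weyl algebra over
$\Lambda=B[\lambda^{\pm1}]$ with generators $t^{\pm1},\p_t,w,\p_w$, and it can be
reduced modulo any maximal ideal $\m\subset B$. The intersection of these ideals is
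zero.

Let $k=B/\m$ have characteristic $p$. Consider the central subalgebra
$$Z=k[\lambda^{\pm1}][t^{\pm p},w^p,\p_w^p,\p_t^p].$$
The $p$-th derivative of a Laurent polynomial is zero. Hence, by (\ref{jac}),
$\e(f(w))$ acts on $Z$ by $\p_w^p\mapsto\p_w^p-f_z(w)^p$,
$\p_t^p\mapsto\p_t^p-f_t(w)^p$, and $\e(f(\p_w))$ acts by
$w^p\mapsto w^p+f_z(\p_w)^p$, $\p_t^p\mapsto\p_t^p-f_t(\p_w)^p$. Therefore
\begin{equation}\label{conj}
\gamma_\lambda|_Z=\sigma\circ\gamma|_Z\circ\sigma^{-1},
\end{equation}
where $\sigma$ fixes $\lambda$ and $t^p$, multiplies $w^p$ and $\p_w^p$ by $\lambda^p$,
and multiplies $\p_t^p$ by $\lambda^{2p}$.

By hypothesis, $\gamma^{\pm1}(w)$ and $\gamma^{\pm1}(\p_w)$ have no pole at $t=0$.
By (\ref{conj}), the $p$-th powers of $\gamma_\lambda^{\pm1}(w)$ and
$\gamma_\lambda^{\pm1}(\p_w)$ have no pole modulo $\m$. Since
$k[\lambda^{\pm1}]\langle w,\p_w\rangle$ is a domain, these elements themselves have no
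pole modulo $\m$. This holds for all $\m$, so $\gamma_\lambda$ restricts to an
automorphism of $\Lambda[t]\langle w,\p_w\rangle$. Then $\ad\gamma_\lambda(\p_t)$
preserves this algebra, and the polar part of $\gamma_\lambda(\p_t)$ commutes with $w$
and $\p_w$. Thus
$$\gamma_\lambda(\p_t)=\p_t+H+c,\qquad H\in\Lambda[t]\langle w,\p_w\rangle,\qquad
c=\sum_{j\ge1}c_j(\lambda)t^{-j},\quad c_j\in\Lambda.$$
The hypothesis gives $c_1(1)=-\mu$.

Let us prove that $c_1$ is constant. By (\ref{jac}), the polar part of
$\gamma_\lambda(\p_t^p)$ modulo $\m$ is $c^p+\p_t^{p-1}(c)$. Its coefficient of $t^{-p}$
is $c_1^p-c_1$. By (\ref{conj}), this coefficient lies in $k[\lambda^{\pm p}]$. Hence
$dc_1/d\lambda$ vanishes modulo every $\m$, so it is zero.

Finally, let $\dagger$ be the anti-automorphism of $\WW$ which is identical on $\KK$ and
sends $w,\p_w,\p_t$ to $iw,i\p_w,-\p_t$, where $i^2=-1$. Conjugation by $\dagger$ takes
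$\e(f)$ to $\e(-f^\dagger)$, so it takes $\gamma_1$ to $\gamma_i$. Applying this to
$\p_t$ we get $c_1(i)=-c_1(1)$. Hence $c_1=0$ and $\mu=0$.
\end{proof}

\begin{corollary}\label{cor23}
The rule $\res(\tau_\mu\gamma)=\mu$, $\gamma\in\EE$, defines a homomorphism
$\res:\GG\to\C$ which vanishes on $\EE$ and on $\GG_+$.
\end{corollary}

\begin{proof}
Combine Lemma \ref{lem21} a) with Proposition \ref{prop22}. The latter, applied to the
identity, shows that $\mu$ is unique.
\end{proof}

\subsection{Changes of coordinate and the Fourier transform}
For $a\in\KK$, $k\in\Z$, the substitution $w\mapsto a+t^kw$ induces
$\kappa_{a,k}\in\GG$:
$$w\mapsto a+t^kw,\qquad\p_w\mapsto t^{-k}\p_w,\qquad
\p_t\mapsto\p_t-a_t\,t^{-k}\p_w-\frac kt\,w\p_w.$$
Let $J\in\GG_+$ be the Fourier transform, $w\mapsto-\p_w$, $\p_w\mapsto w$,
$\p_t\mapsto\p_t$.

\begin{lemma}\label{lem24}
One has $\res\kappa_{a,k}=k/2$.
\end{lemma}

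\begin{proof}
The group generated by $\e(bw^2)$, $\e(b\p_w^2)$, $b\in\KK$, acts on $\KK w+\KK\p_w$
through the whole of $SL_2(\KK)$. It preserves the $\KK$-span $\mathfrak{s}$ of the
symmetrized products $w^2$, $w\p_w+\frac12$, $\p_w^2$, and also the coset
$\p_t+\mathfrak{s}$. Take $\gamma$ in this group with $\gamma(w)=t^kw$,
$\gamma(\p_w)=t^{-k}\p_w$. Since $\gamma(\p_t)$ commutes with these two elements, it
equals $\p_t-\frac kt(w\p_w+\frac12)$. Hence
$\kappa_{a,k}=\tau_{k/2}\,\gamma\,\e(a\p_w)$.
\end{proof}

As in \cite{BD}, the factor $\frac12$ is the difference between the symmetric and the
normal ordering.

\begin{lemma}\label{lem25}
Let $k+k'\le0$. Then there are $\phi,\psi\in\KK[w]$ and $\Theta\in\GG_+$ such that
$$\kappa_{a',k'}\,J\,\kappa_{a,k}^{-1}=\tau_{(k'-k)/2}\;\e(\psi)\,\Theta\,\e(\phi).$$
\end{lemma}

\begin{proof}
Denote the left hand side by $T$. Then $T(w)=s\p_w+b$, where $s=-t^{-k-k'}\in R$ and
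$b=-t^{-k}a$. Put
$$\Theta=\e(s\p_w^2/2)\in\GG_+,\qquad\psi=(w^2/2-bw)/s.$$
By (\ref{elem}), $\e(\psi)\Theta(w)=s\p_w+b$. So $T'=\Theta^{-1}\e(-\psi)T$ is identical
on $\KK[w]$. This subalgebra is its own centralizer, hence $T'$ adds to $\p_t$ and
$\p_w$ the coefficients of a closed $1$-form over $\KK[w]$. Any such form is
$\mu\,dt/t-d\phi$ with $\phi\in\KK[w]$, so $T'=\tau_\mu\e(\phi)$. Taking residues we
find $\mu=(k'-k)/2$.
\end{proof}

\section{Changing the polarization}

\subsection{Local structure of a fibration}
Let $\pi:X\to C$ be an $\A^1$-fibration of a smooth affine surface, $K=\C(C)$, and $u$
a coordinate on the generic fibre. It is known that each closed fibre, with its reduced
structure, is a disjoint union of affine lines, and that $\pi$ is locally trivial if
all fibres are reduced and irreducible (\cite{Mi}, Chapter 3, \S1). At every point
$c\in C$ we fix a local parameter $x$, taken in $\OO(C)$ if $C$ is affine. The
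following charts are standard, cf.\ \cite{Fi}.

\begin{lemma}\label{lem31}
Let $L$ be a component of multiplicity $m$ of the fibre over $c$. The completion of
$\OO(X)$ along $L$ can be identified with $\C[w][[t]]$ so that
$$x=t^m,\qquad u=a+t^kw,\qquad a\in\C[t^{\pm1}],\quad k\in\Z.$$
\end{lemma}

\begin{proof}
The normal bundle of $L\cong\A^1$ is trivial, so the completion is $\C[w][[t]]$. Since
$L$ does not meet the other components, $x/t^m$ is a unit. Every unit of this ring is an
$m$-th power, so we may take $x=t^m$. As $dx\wedge du\ne0$, some coefficient of the
series $u\in\C[w]((t))$ is not constant. Let the first one stand at $t^k$, and write
$u=a+t^kw'$. Then $\OO(X)\subset\KK[w']$. The reduction $\bar w'$ modulo $t$ is not
constant, so an element of $\KK[w']$ without a pole lies in $R[w']$. Hence
$\OO(L)=\C[\bar w']$, and we may replace $w$ by $w'$.
\end{proof}

We write $k_L=k$, $\kappa_L=\kappa_{a,k}$. Note that
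\begin{equation}\label{kl}
\ord_L(dx\wedge du)=k_L+m_L-1.
\end{equation}

For the rest of Section 3 the curve $C$ is affine. Let $\Db$ be the algebra of
differential operators on $K[u]$. It is the localization of $D(X)$ at
$\OO(C)\setminus0$. Let $j:\Db\to\WW$ be the embedding given by $x\mapsto t^m$,
$u\mapsto w$; it depends only on $c$ and $m$. The expression of an operator in the
chart of Lemma \ref{lem31} is its image under $\iota_L=\kappa_L\circ j$. Regularity of
an operator can be tested in codimension one and after completion, so
$$D(X)=\bigcap_L\iota_L^{-1}(\WW_+).$$
More generally, for a divisor $\Delta=\sum\mu_LL$ with complex coefficients, supported
in the fibres, put
$$D(X,\Delta)=\bigcap_L\iota_L^{-1}\big(\tau_{\mu_L}(\WW_+)\big).$$
Since $\tau_\mu(P)=t^{-\mu}Pt^\mu$, this is the algebra of operators twisted by
$\OO(\Delta)$. Its polarization $\OO(X)$ has class $[\Delta]$.

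A rational $1$-form $\alpha$ on $C$ defines an automorphism $\tau(\alpha)$ of $\Db$,
identical on $K\langle u,\p_u\rangle$ and sending $\p_x$ to $\p_x+\alpha/dx$.

\begin{lemma}\label{lem32}
a) For any divisor $\delta$ on $C$ with complex coefficients there is an isomorphism
$D(X,\Delta)\cong D(X,\Delta+\pi^*\delta)$ identical on $\OO(X)$.

b) Let $0\ne h\in\OO(C)$, $U=\{h\ne0\}$. Let $\phi_L\in\KK[w]$ be given for all $L$ over
$C\setminus U$. Then there is $f\in\OO(\pi^{-1}U)$ such that
$\iota_L(f)-\phi_L\in R[w]$ for all these $L$.
\end{lemma}

\begin{proof}
a) Since $C$ is affine, there is a form $\alpha$ with at most simple poles and with
residue $\delta_c$ at each $c$. In the chart at $L$, $\tau(\alpha)$ acts as
$\tau_{m_L\delta_c}\e(f)$ for some $f\in R$. So $\tau(\alpha)$ is the required map.

b) The $h$-adic completion of $\OO(X)$ is $\prod_L\C[w][[t]]$, and the quotient
$\OO(X)[1/h]/\OO(X)$ does not change under completion. Hence the polar parts of $f$
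along the $L$ can be prescribed arbitrarily. Finally, $\iota_L(f)\in\KK[w]$.
\end{proof}

\subsection{A formula for the class}
The next theorem is the precise form of (\ref{mF}).

\begin{thm}\label{thm33}
Let $X\to C$ and $Y\to C$ be $\A^1$-fibrations of smooth affine surfaces over an affine
curve. Suppose that over each point there is a bijection of components $L\mapsto L'$
preserving multiplicities. Then there is an isomorphism, identical on $\OO(C)$,
$$D(X)\cong D(Y,\Delta),\qquad\Delta=\frac12\sum_L(\ell_{L'}-\ell_L)L'.$$
\end{thm}

\begin{proof}
Let $u,v$ be coordinates on the generic fibres. Choose $h\in\OO(C)$ such that over
$U=\{h\ne0\}$ they identify both surfaces with $U\times\A^1$. Replace $v$ by $h^{-N}v$
with $N$ large. By (\ref{kl}), we then have $k_L+k_{L'}\le0$ for all $L$ over
$C\setminus U$. By (\ref{kl}) and Lemma \ref{lem32} a), we may take
$\Delta=\sum\mu_LL'$ with $\mu_L=(k_{L'}-k_L)/2$. This divisor lies over $C\setminus U$.

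Identify $v$ with $u$, so that both algebras lie in $\Db$. For each $L$ over
$C\setminus U$, Lemma \ref{lem25} gives
$$\kappa_{L'}J\kappa_L^{-1}=\tau_{\mu_L}\e(\psi_L)\Theta_L\e(\phi_L).$$
Apply Lemma \ref{lem32} b) once on $X$ and once on $Y$. We obtain
$f,g\in\OO(U)[u]$ such that $\phi_L-\iota_L(f)$ and $\psi_L-\iota_{L'}(g)$ lie in $R[w]$.
Put
$$\ff=\e(-g)\circ J\circ\e(-f),$$
where $J$ now denotes the Fourier transform of $\Db$ in the variable $u$. This
automorphism is identical on $K$ and preserves $D(U\times\A^1)$. Since $m_L=m_{L'}$, the
embedding $j$ is the same for $L$ and $L'$, and it commutes with $J$. Therefore
$$\iota_{L'}\circ\ff=\tau_{\mu_L}\circ
\e\big(\psi_L-\iota_{L'}(g)\big)\,\Theta_L\,\e\big(\phi_L-\iota_L(f)\big)\circ\iota_L.$$
The three middle factors belong to $\GG_+$. So $\iota_L(P)\in\WW_+$ if and only if
$\iota_{L'}(\ff P)\in\tau_{\mu_L}(\WW_+)$. Hence $\ff$ maps $D(X)$ onto $D(Y,\Delta)$.
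\end{proof}

\begin{thm}\label{thm34}
Two $\A^1$-fibrations $X\to C$, $Y\to C$ of smooth affine surfaces over an affine curve
are similar if and only if there is an isomorphism $D(X)\cong D(Y)$ identical on
$\OO(C)$.
\end{thm}

\begin{proof}
If the fibrations are similar, the divisor $\Delta$ of Theorem \ref{thm33} is a
pull-back from $C$, and Lemma \ref{lem32} a) applies.

Conversely, let $\ff$ be such an isomorphism. We identify the generic fibres and extend
$\ff$ to an automorphism of $\Db$ identical on $K$. By Dixmier's theorem over $K$, as
in Lemma \ref{lem21} a), $\ff$ is the product of some $\tau(\alpha)$ and of
automorphisms $\e(f)$ with $f\in K[u]$ or $f\in K[\p_u]$. So for each $c$ and $m$ there
is $\hat\ff\in\GG$ such that
\begin{equation}\label{resa}
\hat\ff\circ j=j\circ\ff,\qquad\res\hat\ff=m\operatorname{Res}_c\alpha.
\end{equation}

Let us construct the bijection of components over $c$. The centralizer $Z_X$ of $x$ in
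$D(X)$ is the kernel of the left $\OO(X)$-linear map $P\mapsto[P,x]$. It can therefore
be computed after the flat extension of scalars to $\prod_L\C[w][[t]]$, where it consists
of the operators not involving $\p_t$. Hence the completion of $Z_X$ at $c$ is
$\prod_LA_1[[t]]$, where $A_1=\C\langle w,\p_w\rangle$. Each factor is a domain with
centre $R$. So $\ff$ induces a bijection $L\mapsto L'$ and continuous isomorphisms
$\ff_L:A_1[[t]]\to A_1[[t]]$ with $\ff_L\iota_L=\iota_{L'}\ff$ on $Z_X$. From
$\ff_L(t^{m_L})=t^{m_{L'}}$ we get $m_L=m_{L'}$ and $\ff_L(t)=\zeta t$ with
$\zeta^{m_L}=1$. We change the chart at $L'$ so that $\zeta=1$. By (\ref{kl}), this does
not affect $k_{L'}$.

Put $\Phi=\kappa_{L'}\hat\ff\kappa_L^{-1}\in\GG$, so that $\Phi\iota_L=\iota_{L'}\ff$.
We claim that $\Phi\in\GG_+$. Extend $\ff_L$ to $A_1((t))$. The maps $\Phi$ and $\ff_L$
are $\KK$-linear and agree on $\iota_L(Z_X)$, which spans $A$ over $\KK$. Since
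$A_+=A\cap A_1[[t]]$, it follows that $\Phi(A_+)=A_+$. Choose $N$ with
$t^N\Phi(\p_t)\in\WW_+$. As $X$ is affine, it has a vector field $\xi$ with
$$\iota_L(\xi)=\p_t+t^N(q_1\p_t+q_2\p_w),\qquad q_1,q_2\in R[w].$$
The map $\Phi$ sends both $\iota_L(\xi)$ and the last summand into $\WW_+$. Hence
$\Phi(\p_t)\in\p_t+A_+$, which proves the claim.

By Corollary \ref{cor23}, Lemma \ref{lem24} and (\ref{resa}),
$$0=\res\Phi=\tfrac12(k_{L'}-k_L)+m_L\operatorname{Res}_c\alpha.$$
In view of (\ref{kl}), this is condition 2) of Definition \ref{defsim}.
\end{proof}

Theorem \ref{th2} a) follows. To obtain Theorem \ref{th1}, fibre $X_{n,g}$ over $\A^1$
by $x$. The fibre over $0$ consists of $r$ reduced lines, and every other fibre is one
reduced line. The form $dx\wedge dz/x^n$ has no zeros or poles, so all $\ell_L$ vanish.
Thus, for fixed $r$, all these fibrations are similar.

\subsection{Contractible threefolds}
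\begin{proof}[Proof of Theorem \ref{th4}]
We use the analogues of $\WW$, $\EE$, $\EE_0$ with two variables $z,u$ in place of $w$,
each elementary automorphism acting in one of them. Lemma \ref{lem21} b) holds with the
same proof.

The open set $t\ne0$ of $V_q$ is $V^\circ=\operatorname{Spec}\C[t^{\pm1},z,u]$. Let
$\BB_q\subset\WW$ consist of the operators preserving the subring
$R\otimes_{\C[t]}\OO(V_q)$ of $\KK[z,u]$. Functions and vector fields on $V_q$ preserve
this subring, and its intersection with $\OO(V^\circ)$ is $\OO(V_q)$. Hence
$$D(V_q)=D(V^\circ)\cap\BB_q,\qquad\WW=\bigcup_Nt^{-N}\BB_q.$$
The substitution $z\mapsto q^{-1/2}z$, $u\mapsto q^{-1/3}u$ is defined over $R$ and takes
$z^2+u^3+t$ to $q^{-1}(z^2+u^3+tq)$. So it induces an automorphism $\gamma$ of $\WW$ with
$\gamma(\BB_1)=\BB_q$. A rescaling of one variable by a unit of $R$ belongs to $\GG_+$,
and $\GG_+\subset\EE$ by Corollary \ref{cor23}. Thus $\gamma\in\EE$. By Lemma
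\ref{lem21} b), some element of $\EE_0$ also maps $\BB_1$ onto $\BB_q$. It preserves$D(V^\circ)$, so it maps $D(V_1)$ onto $D(V_q)$.
\end{proof}

\section{Classification of surfaces}

\subsection{Ad-nilpotent operators}
Functions are ad-nilpotent in $D(X)$ and form a maximal commutative subalgebra. Call $X$
{\em differentially rigid} if $D(X)$ has no other ad-nilpotent elements. This is
equivalent to the commutativity of the set of ad-nilpotent elements, so it is a property
of the algebra $D(X)$. A differentially rigid variety is clearly determined by $D(X)$.
Therefore Theorem \ref{th3} a) follows from the next statement.

\begin{propn}\label{prop41}
A smooth affine surface $X$ which is not differentially rigid has an $\A^1$-fibration
over an affine curve or over $\PP^1$.
\end{propn}

\begin{proof}
Let $H$ be the symbol of an ad-nilpotent operator of order $n\ge1$. The derivation
$\{H,\cdot\}$ of $\OO(T^*X)$ is locally nilpotent and is not zero on $\OO(X)$. So its
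general orbits project to nonconstant maps $\A^1\to X$, and $X$ is dominated by the
product of a curve and $\A^1$. Hence its logarithmic Kodaira dimension is $-\infty$. By
the theorem of Miyanishi, Sugie and Fujita (\cite{MS}, \cite{Mi}), such a surface contains
an open subset $U\times\A^1$. The lines of this cylinder are closed in the affine surface
$X$, so the projection has no base points and extends to an $\A^1$-fibration $X\to C$.

It remains to exclude that $C$ is projective of positive genus. In that case the orbits
lie over points of $C$, so $\{H,K\}=0$. Hence $H=h\eta^n$, where $h\in K[u]$ and $\eta$ is
the symbol of $\p_u$. The derivation is locally nilpotent on $K[u,\eta]$, so its kernel
there contains the factors of $H$. In particular $\{H,\eta\}=0$, that is, $h\in K$.

Let $f=bu^d+\cdots\in\OO(X)$ have degree $d$ in $u$. In the charts of Lemma \ref{lem31},
regularity of $H$ and $f$ gives $\ord_Lh\ge nk_L$ and $\ord_Lb\ge-dk_L$ for all $L$. So
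$b^nh^d$ has no poles on $C$ and is constant. Thus $d$ determines $b$ up to a scalar, and
the functions of degree at most $d$ form a space of dimension at most $d+1$. This is
impossible, since $\OO(X)$ contains two algebraically independent elements.
\end{proof}

\begin{propn}\label{prop42}
Let $X\to C$ be an $\A^1$-fibration over an affine curve $C\not\cong\A^1$. Then $\OO(C)$ is
the centralizer of the set of ad-nilpotent elements of $D(X)$.
\end{propn}

\begin{proof}
This set contains $\OO(X)$ and a vector field $h\p_u$ with $0\ne h\in\OO(C)$. So its
centralizer lies in $\OO(X)\cap K=\OO(C)$.

Conversely, let $P$ be ad-nilpotent and $f\in\OO(C)$. Choose a finitely generated ring
$B\subset\C$ over which $X\to C$, $f$ and $P$ are defined. Let $D_B$ be the algebra of
crystalline differential operators on the model of $X$, i.e.\ the enveloping algebra of
its tangent algebroid. Enlarging $B$, we may assume that the models of $X$ and $C$ are
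smooth with geometrically connected fibres, that all reductions of $C$ have the same
genus and number of punctures as $C$, and that $\rho=\exp(s\ad P)$ is an automorphism of
$D_B[s]$.

Reduce modulo a maximal ideal $\m\subset B$, of residue characteristic $p$. The algebra
$D_B/\m D_B$ is a domain, and its centre $Z$ contains the $p$-th powers of functions.
Since $\rho$ preserves $Z[s]$, its restriction to the $p$-th powers of functions on $C$
defines a morphism from the affine line over the fraction field of $Z$ to the Frobenius
twist of $C$. This curve has positive genus or at least two punctures, so the morphism is
constant. Hence $\rho(f)^p$, and so $\rho(f)$, has degree zero in $s$. We obtain
$[P,f]\in\m D_B$ for all $\m$. But $D_B$ is a projective module over a finitely generated
domain containing $B$, so $\bigcap_\m\m D_B=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2} b)]
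Identify $D(X)$ with $D(Y)$ and suppose $X\not\cong Y$. Then neither surface is
differentially rigid. Proposition \ref{prop41} gives fibrations $X\to C$ and $Y\to C'$,
and by hypothesis $C$ is affine and different from $\A^1$. By Proposition \ref{prop42},
$\OO(C)$ commutes with $\OO(Y)$, so $\OO(C)\subset\OO(Y)$. The resulting dominant map
$Y\to C$ contracts all affine lines and hence factors through $C'$. So $C'$ is also affine
and different from $\A^1$. Now Proposition \ref{prop42} gives $\OO(C)=\OO(C')$, and
Theorem \ref{thm34} applies.
\end{proof}

\subsection{Surfaces determined by their operators}
We need non-isomorphic surfaces with similar fibrations. They are obtained by lengthening
a degenerate fibre, a device familiar from the cancellation problem, cf.\ \cite{FKZ}.

\begin{lemma}\label{lem43}
Let $X\to C$ be an $\A^1$-fibration over an affine curve, with a reducible or non-reduced
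fibre. Then infinitely many pairwise non-isomorphic smooth affine surfaces have a
fibration similar to it.
\end{lemma}

\begin{proof}
Let the degenerate fibre lie over $c$. Blow up a point of a component $L$ and delete the
strict transform of $L$. The new surface is smooth and affine, and $L$ is replaced by a
line of the same multiplicity, with $\ell_L$ increased by one. Do this $Nm_L$ times for
each $L$ over $c$. We get a surface $X_N$ with a fibration similar to the given one. We
shall define a number $\nu(X)$, depending only on the surface, such that
$\nu(X_N)\to\infty$.

Take a smooth completion of $X$ whose boundary has simple normal crossings. For a boundary
component $E$, call the connected components of the union of the other boundary components
the {\em branches} at $E$. Call a branch {\em trivial} if its intersection lattice is
negative definite and unimodular. Blowing up a boundary point either creates a trivial
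branch at $E$, or adds an orthogonal summand $\langle-1\rangle$ to the lattice of one
branch. So the number of nontrivial branches and the absolute values of their determinants
depend only on the valuation $E$. A curve not contained in a fixed completion has at most
two branches when it first appears. Hence only finitely many $E$ have three or more
nontrivial branches. Let $\nu(X)$ be the largest absolute value of the determinant of a
branch at such an $E$, or $0$ if there is none.

Choose a completion of $X$ on which $\pi$ extends to a $\PP^1$-fibration. Its boundary
contains a section $S$ and, as $C$ is affine, a whole fibre. The fibre over $c$ together
with $S$ is a tree. Each closure $\bar L$ has only one point outside $X$, so it is an end
of this tree. The boundary of the corresponding completion of $X_N$ contains, in addition,
for each $L$ a chain $G_0=\bar L,G_1,\dots,G_n$, where $n=Nm_L-1$ and $G_i^2=-2$ for
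$i\ge1$. It is followed by a $(-1)$-curve $G_{n+1}$ which is not in the boundary.

Let $E$ be a boundary component of $X$ in the fibre over $c$. In the boundary of $X_N$, the
branch at $E$ containing $S$ is nontrivial, since it contains a whole fibre. Let $\beta$ be
another branch, containing some $\bar L$. Let $d_i$ be the absolute value of the
determinant of $\beta$ with $G_{i+1},\dots,G_n$ removed. Then $d_i=2d_{i-1}-d_{i-2}$ for
$2\le i\le n$. The divisor $\beta+G_{n+1}$ is a proper part of a fibre, so it is negative
definite, which gives $d_n-d_{n-1}\ge1$. Hence $d_n>n\ge N-1$. It remains to find $E$ with
such a branch $\beta$ and with a third nontrivial branch.

If there are two components $L_1,L_2$ over $c$, take for $E$ the vertex at which the paths
from $S$ to $\bar L_1$ and $\bar L_2$ separate. Suppose there is only one component $L$, with
$m_L>1$. Let $E_1,\dots,E_r=\bar L$ be the path in the fibre from $S$ to $\bar L$. Assume
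that all side branches of this path are unimodular. The fibre has zero intersection with
each of its components. So the multiplicities on a side branch at $E_i$ are divisible by
that of $E_i$. By descending induction, the multiplicities of all $E_i$ are then divisible
by $m_L$. But $E_1$ meets the section and has multiplicity one. Hence some $E_i$, $i<r$,
has a nontrivial side branch, and we take $E=E_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th3} b)]
If some fibre is reducible or non-reduced, $X$ is not determined by $D(X)$, by Lemma
\ref{lem43} and Theorem \ref{th2} a). Otherwise $X$ is an $\A^1$-bundle over an affine
curve, hence the total space of a line bundle. All line bundles over $C$ are similar. If $C$
is irrational, it has a nontrivial line bundle. Its total space is not isomorphic to
$C\times\A^1$, because an isomorphism would have to preserve the fibrations. So again $X$ is
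not determined by $D(X)$.

Let finally $C$ be rational, so that $X\cong C\times\A^1$, and let $D(Y)\cong D(X)$.
Comparing Gelfand--Kirillov dimensions we see that $Y$ is a surface. It is not
differentially rigid, so it has an $\A^1$-fibration $Y\to C'$. By Quillen's theorem on
filtered rings (\cite{Qu}, \S6, Theorem 7), $K_0(D(Y))\cong K_0(Y)$, and similarly for $X$.
Hence $K_0(Y)=\Z$ and $\Pic Y=0$. Now $\Pic Y$ is the free abelian group on the components
of the fibres, modulo pull-backs of principal divisors. So all fibres are reduced and
irreducible, and $\Pic C'=0$. Thus $C'$ is an open subset of $\A^1$ and
$Y\cong C'\times\A^1$. The units of $D(Y)$ are those of $\OO(C')$. They are constant if
$C'=\A^1$, and generate $\OO(C')$ otherwise. The same holds for $X$, so $C'\cong C$.
\end{proof}

Note that the total spaces of a trivial and of a nontrivial line bundle over an irrational
affine curve stay non-isomorphic after multiplication by any $\A^n$, although their rings of
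differential operators are isomorphic. So the failure of the isomorphism problem is not
confined to counterexamples to cancellation.

\end{document}
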